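# Balancing all partial sums in any norm: the prefix Komlós and ℓ∞ Steinitz problems up to logarithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every norm on $\mathbb R^d$, every sequence in the Euclidean unit ball can be signed so that all partial sums have norm at most $C\log^5(2d)\,\mathbb E\|g\|$, where $g$ is a standard Gaussian vector. The bound does not depend on the length of the sequence. It lowers the best bound for the prefix Komlós problem from $O(\sqrt d)$ to $O(\log^{11/2}d)$, and for the Steinitz constant of $\ell_\infty^d$ from $O(d)$ to $O(\sqrt d\log^{11/2}d)$. In every norm, balancing all partial sums, among any number of classes, costs at most a polylogarithmic factor more than balancing a single sum.

## 1. Introduction

Let $X=(\mathbb R^d,\|\cdot\|)$ have unit ball $B_X$, and let $K$ be a symmetric convex body. Let $\operatorname{pre}(K,X)$ be the least $W$ such that every finite sequence $v_1,\dots,v_n\in K$ has signs $\varepsilon_t=\pm1$ with
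$$\max_{k\le n}\Big\|\sum_{t\le k}\varepsilon_tv_t\Big\|\le W .$$
The vector balancing constant $\operatorname{vb}(K,X)$ is defined in the same way, using only $k=n$. The Steinitz constant $\operatorname{st}(X)$ is the least $W$ such that every zero-sum family in $B_X$ can be ordered with all partial sums of norm at most $W$. Chobanyan showed that $\operatorname{st}(X)\le\operatorname{pre}(B_X,X)$; see [BN, Theorem 1.8]. We write $|\cdot|$ for the Euclidean norm and $B$ for its unit ball.

### Previous results

Bárány and Grinberg [BG] proved $\operatorname{pre}(B_X,X)\le2d$, and Grinberg and Sevast'yanov [GS] proved $\operatorname{st}(X)\le d$. Bárány and Doerr [BD] extended the first bound to partitions into any number of classes. They remarked that much better bounds most likely hold for particular norms. The central conjectures ask for $O(\sqrt d)$ in $\ell_2^d$ and in $\ell_\infty^d$ [BN].

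* **Euclidean norm.** The conjecture was recently proved by OpenAI [OA].
* **Maximum norm.** Spencer [Sp] obtained $O(\sqrt d)$ when $n=O(d)$, and Banaszczyk [Ba] obtained $O(\sqrt{d\log(dn)})$. The best bound independent of $n$ has remained $O(d)$.
* **Prefix Komlós problem.** Guo, Fang and Lu [GFL] proved the Komlós conjecture $\operatorname{vb}(B,\ell_\infty^d)=O(1)$. For $\operatorname{pre}(B,\ell^d_\infty)$ the best bounds were $\Omega(\sqrt{\log d})$, due to Kintali, and $O(\sqrt d)$, from [OA]. Hollom [Ho] presents the lower bound and records the gap as an open problem.

### New results

**Theorem 1.** For every norm on $\mathbb R^d$,
$$\operatorname{pre}(B,X)\le C\log^5(2d)\;\mathbb E\|g\|,$$
where $C$ is an absolute constant.

**Corollary 2.**

(a) $\operatorname{pre}(B,\ell_\infty^d)\le C\log^{11/2}(2d)$.

(b) For $X=\ell_p^d$ with $2\le p\le\infty$, we have $\operatorname{st}(X)\le\operatorname{pre}(B_X,X)\le C\sqrt d\,\log^{11/2}(2d)$.

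(c) For all $K$ and $X$, we have $\operatorname{vb}(K,X)\le\operatorname{pre}(K,X)\le C\log^{15/2}(2d)\operatorname{vb}(K,X)$.

(d) For every $r$, every finite sequence in $K$ has a partition into classes $I_1,\dots,I_r$ such that, for all $j$ and $k$,
$$\Big\|\sum_{t\le k,\ t\in I_j}v_t-\frac1r\sum_{t\le k}v_t\Big\|\le C\log^{15/2}(2d)\operatorname{vb}(K,X).$$
The same bound holds for the discrepancy of $r$-selections from subsets of $K$, in the sense of [BD].

Hadamard matrices give a lower bound of order $\sqrt d$ in (b). Thus (a)–(c) are sharp up to powers of $\log d$. We do not remove these logarithms, so the exact $O(\sqrt d)$ conjecture for $\ell_\infty^d$ remains open. The proof gives no efficient algorithm.

### Method

Minimax reduces Theorem 1 to a martingale inequality. In it, an adversary chooses a random time and a random functional with which to test the partial sum. A union bound over the time would cost $\sqrt{\log n}$.

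Instead, we reveal the time gradually, through nested windows. In each window a linear filter keeps our partial sums nearly orthogonal to the conditional mean of the functional, wherever this is possible. The remaining contributions form a single martingale transform and a telescoping sum.

The convex relaxation is influenced by [GFL] and [KL]. Linear damping of partial sums is used in [ALS] and [OA]. The tree in Section 4 is modelled on Simon's factorization forests [Si].

Besides classical facts, the proof of Theorem 1 uses two results.

* **Talagrand's comparison theorem** [Ve, §8.6]. If $\mathbb P(|\langle x,Y\rangle|>s)\le2e^{-s^2/K^2}$ for all unit $x$ and all $s>0$, then $\mathbb E\|Y\|\le CK\,\mathbb E\|g\|$.
* **The Lieb–Tropp inequality** [Tr]. If $(\mathcal G_k)$ is a filtration and the $A_k$ are $\mathcal G_{k+1}$-measurable symmetric $d\times d$ matrices, then $\mathbb E\operatorname{tr}\exp\sum_k\big(A_k-\log\mathbb E[e^{A_k}\mid\mathcal G_k]\big)\le d$.

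A *John matrix* of a symmetric compact convex set $K$ is a positive semidefinite $M$ with $MB\subseteq K\subseteq\sqrt d\,MB$. One exists by John's theorem.

## 2. The dual inequality

Scale the norm so that $\mathbb E\|g\|=1$. The dual norm then satisfies $|u|\le2\|u\|_*$.

Let $v_1,\dots,v_n\in B$. Take a finite probability space $(\Omega,\mathbb P)$ without null points, a filtration $\mathcal F_0\subseteq\dots\subseteq\mathcal F_n$ with conditional expectations $\mathbb E_t$, and arbitrary random vectors $b_1,\dots,b_n$. Put
$$\theta_t=\sum_{u\ge t}b_u,\qquad \xi_t=\mathbb E_t\langle v_t,\theta_t\rangle,\qquad a_t=\mathbb E_{t-1}|\xi_t|-|\mathbb E_{t-1}\xi_t|\ge0 .$$

**Theorem 3.** There are absolute constants $C_0,C_4$ such that, for $0<\gamma\le1$,
$$\sum_t\mathbb Ea_t\le\gamma\sum_t\mathbb E|\xi_t|+W(\gamma)\sum_t\mathbb E\|b_t\|_*,\qquad W(\gamma)=\frac{C_4}{\gamma}\log^5\frac{C_0d}{\gamma}.$$

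*Proof of Theorem 1.* Take $\Omega=\{\pm1\}^n$ with the uniform measure and the coordinate filtration. Let $y_t(\omega_1,\dots,\omega_{t-1})$ range over $[-2,2]$, and let $(b_t)$ range over $\sum_t\mathbb E\|b_t\|_*\le1$. Consider
$$\sum_k\mathbb E\Big\langle b_k,\sum_{t\le k}(y_t+\omega_t)v_t\Big\rangle=\sum_t\mathbb E(y_t+\omega_t)\xi_t .$$
For fixed $b$, its minimum over $y$ is at most
$$\sum_t\mathbb E\big(|\xi_t|-2|\mathbb E_{t-1}\xi_t|\big)=2\sum_t\mathbb Ea_t-\sum_t\mathbb E|\xi_t|\le2W(\tfrac12).$$
By the minimax theorem, some $y$ satisfies $\|\sum_{t\le k}(y_t+\omega_t)v_t\|\le2W(\frac12)$ for all $k$ and all $\omega$.

Now construct a product measure on $\Omega$, one coordinate at a time. The first $t-1$ factors determine the mean $\bar y_t\in[-2,2]$ of $y_t$. Choose a sign $\varepsilon_t$ with $|\varepsilon_t-\bar y_t|\le1$, and give $\omega_t$ mean $\varepsilon_t-\bar y_t$. Then $y_t+\omega_t$ has mean $\varepsilon_t$, and convexity of the norm finishes the proof. ∎

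Sections 2–7 prove Theorem 3 by induction on $n$, for all $\gamma$ at once. The induction hypothesis is used only in Lemma 7, which is vacuous for $n=1$.

### Parameters

Set
$$R=\frac{C_0d}\gamma,\quad \ell=\log R,\quad L=\lceil R^2\rceil,\quad \sigma=R^{-C_1},$$
$$N=\lceil e^{C_2\ell^2}\rceil,\quad \delta=N^{-8},\quad c=\frac{\gamma^2}{C_3\log N}.$$
The large absolute constants are chosen in the order $C_1,C_2,C_3,C_4,C_0$. In particular, $c\ge R^{-3}$, $\log N\le R$, and $2^{-L}\le N^{-1}\le\sigma$.

The letter $C$ denotes constants independent of $C_0,\dots,C_4$. We write $x\lesssim y$ for $x\le R^Cy$. A quantity is *negligible* if it is $\lesssim\sigma^{1/4}$. We take $C_1$ so large that the negligible terms below sum to less than 1.

We have $R^{-3}W(\gamma)\le\gamma/2$. By homogeneity and a limit, it therefore suffices to assume that positive random variables $m_t\ge\|b_t\|_*+R^{-3}|\xi_t|$ satisfy $\sum_t\mathbb Em_t=1$, and to prove
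$$\sum_t\mathbb Ea_t\le\frac\gamma2\sum_t\mathbb E|\xi_t|+W(\gamma).\tag{1}$$

### Reachable sets

For an interval $I\subseteq[n]$ put
$$m(I)=\sum_{t\in I}m_t,\quad \theta_I=\theta_{\min I},\quad\theta_I^+=\theta_{\max I+1},\quad \mathcal F_I=\mathcal F_{\min I-1},$$
and let $\mathbb E_I$ be conditional expectation on $\mathcal F_I$. Define
$$\mathcal R_I=\Big\{\sum_{t\in I}x_tv_t:\ |x_t|\le1,\ \Big|\sum_{t\in I'}x_tv_t\Big|\le1\text{ for all intervals }I'\subseteq I\Big\}.$$
This symmetric convex subset of $B$ increases with $I$ and contains $v_t$ for $t\in I$. For $y=\sum x_tv_t\in\mathcal R_I$, summation by parts gives
$$\sum_{t\in I}x_t\langle v_t,\theta_t\rangle=\langle y,\theta_I^+\rangle+\sum_{u\in I}\Big\langle\sum_{t\le u}x_tv_t,b_u\Big\rangle=\langle y,\theta_I\rangle-\sum_{u\in I}\Big\langle\sum_{t>u}x_tv_t,b_u\Big\rangle .$$
Hence
$$|\langle y,\mathbb E_I\theta_I\rangle|,\ |\langle y,\mathbb E_I\theta_I^+\rangle|\le R^3\,\mathbb E_Im(I)\qquad(y\in\mathcal R_I).\tag{2}$$

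## 3. Two martingale lemmas

In this section $(\beta_k)$ is a martingale with at most $L$ steps on a finite probability space, and $\|\beta_k\|_*\le1$. Its filtration is $(\mathcal G_k)$, with conditional expectations $\mathbb E^k$.

**Lemma 4.** Let $\mathcal G_k\subseteq\mathcal H_k\subseteq\mathcal G_{k+1}$. Let $G_k\succeq0$ be $\mathcal H_k$-measurable matrices with $\sum_kG_k\preceq1$. Let $y_k$ be $\mathcal G_{k+1}$-measurable vectors such that, for every $x$,
$$\mathbb E\big[e^{\langle x,y_k\rangle^2}\mid\mathcal H_k\big]\le e\quad\text{wherever }\langle x,G_kx\rangle\le1 .$$
Then $\mathbb E\sum_k\langle y_k,\beta_{k+1}-\beta_k\rangle\le C\sqrt\ell$.

*Proof.* Put $Y=\sum_k(y_k-\mathbb E^ky_k)$ and $V=\sum_k\mathbb E^kG_k$. The left side equals $\mathbb E\langle Y,\beta_{\rm final}\rangle\le\mathbb E\|Y\|$.

Fix $x$, and put $s_k^2=\langle x,G_kx\rangle$ and $\mu_k=\mathbb E[\langle x,y_k\rangle\mid\mathcal H_k]$. Then $|\mu_k|\le s_k$, and the standard subgaussian estimate gives
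$$\mathbb E\big[e^{\langle x,y_k\rangle-Cs_k^2}\mid\mathcal H_k\big]\le e^{\mu_k-\mu_k^2}\le1+\mu_k+s_k^2 .$$
Applying $\mathbb E^k$ bounds this by $\exp(\mathbb E^k\langle x,y_k\rangle+\mathbb E^ks_k^2)$. Iterating,
$$\mathbb E\,e^{\langle x,Y\rangle-\langle x,Vx\rangle}\le e^{C|x|^2}.\tag{3}$$

Since $e^{-G_k}\preceq1-G_k/2$, the Lieb–Tropp inequality with $A_k=-G_k$ gives $\mathbb E\operatorname{tr}e^{V/2}\le ed$. So the event $6\ell(j-1)\le\|V\|_{\rm op}<6\ell j$ has probability $p_j\le e^{1-j}$. By (3), conditionally on this event $Y$ satisfies the hypothesis of Talagrand's theorem with $K_j=C\sqrt{j\ell\log(2/p_j)}$. Thus $\mathbb E\|Y\|\le C\sum_jp_jK_j\le C\sqrt\ell$. ∎

**Lemma 5.** Let $1\succeq\Pi_0\succeq\Pi_1\succeq\dots\succeq0$ be adapted. Put
$$\kappa_k=|\Pi_k^{1/2}\beta_k|,\qquad \alpha_k=\frac{|(\Pi_k-\Pi_{k+1})^{1/2}\beta_k|}{\kappa_k},\qquad\Delta_k=|\Pi_k^{1/2}(\beta_{k+1}-\beta_k)|,$$
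with $0/0=0$. Then $\mathbb E\sum_k(\alpha_k^2\kappa_k+\alpha_k\Delta_k)\le C\ell^3$.

*Proof.* We first enclose the whole path in a random ellipsoid of small trace.

Given $h>0$, sample $\beta_0$, and then sample each $\beta_k$ whose distance from the span of the earlier samples exceeds $h$. Apply Lemma 4 to the martingale at these stopping times. Take $y_i$ to be the new Gram–Schmidt unit vector, or zero if there is no further sample, and take $G_i=y_iy_i^T$. Each new sample contributes at least $h$. So the span of the samples has expected dimension at most $1+C\sqrt\ell/h$, and it lies within $h$ of every $\beta_k$.

Let $h_j=2^{1-j}$ and $q=\lceil\log_2 2d\rceil$. For $j\le q$, let $U_j$ be the sum of these spans for $h_1,\dots,h_j$. Thus $U_0=\{0\}$. Put $U_{q+1}=\mathbb R^d$ and
$$A=\sqrt{q+1}\,\sum_{j=0}^qh_j\,\mathrm{Proj}_{U_{j+1}\ominus U_j}.$$
Then $|A^{-1}\beta_k|\le1$ for all $k$, and $\mathbb E\operatorname{tr}A\le C\ell^2$.

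The matrices $A_k=(A\Pi_kA)^{1/2}$ decrease, by operator monotonicity of the square root. For any $j$, with $x=A^{-1}\beta_j$,
$$|\Pi_k^{1/2}\beta_j|-|\Pi_{k+1}^{1/2}\beta_j|=|A_kx|-|A_{k+1}x|\le\operatorname{tr}(A_k-A_{k+1}).\tag{4}$$
The right sides sum to at most $\operatorname{tr}A$. Since $\alpha_k^2\kappa_k\le2(\kappa_k-|\Pi_{k+1}^{1/2}\beta_k|)$, we obtain $\mathbb E\sum\alpha_k^2\kappa_k\le C\ell^2$.

Next let $p=1+1/\ell$. The Hessian of $|x|^p$ is at least $p(p-1)|x|^{p-2}$, so
$$\mathbb E^k|\Pi_k^{1/2}\beta_{k+1}|^p\ge\kappa_k^p+\frac1{2\ell}\,\mathbb E^k\big[\Delta_k^2(\kappa_k+\Delta_k)^{p-2}\big].$$
By (4), $|\Pi_k^{1/2}\beta_{k+1}|^p\le\kappa_{k+1}^p+4\operatorname{tr}(A_k-A_{k+1})$. Telescoping gives
$$\mathbb E\sum_k\Delta_k^2(\kappa_k+\Delta_k)^{p-2}\le C\ell^3 .$$
Finally, $\alpha\Delta\le\alpha^2\kappa+2\Delta^2/(\kappa+\Delta)$ for $0\le\alpha\le1$. When $\Delta_k\ge R^{-3}$ we have $(\kappa_k+\Delta_k)^{p-1}\ge e^{-3}$. The other terms $\alpha_k\Delta_k$ sum to at most 1. ∎

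## 4. A tree of bounded depth

**Lemma 6.** There is a deterministic rooted tree of depth less than $L$ whose nodes are intervals. Its root is $[n]$, and the children of a node partition it. There are four kinds of node:

* *points*, which are one-element leaves;
* *separators*, which are also leaves;
* *ordinary* nodes, including the root, which have one or two children, none of them a separator;
* *long* nodes, whose children are alternately separators and ordinary nodes, beginning and ending with a separator. These ordinary children are called *groups*.

The tree has the following two properties.

(a) $\sum_S\mathbb Em(S)\le LN^{-2}$, where $S$ runs over the separators.

(b) Each separator $S$, with parent $I$, has a subspace $V_S$ with orthogonal projection $P_S$ such that $B\cap V_S\subseteq R^C\mathcal R_S$ and $|(1-P_S)y|\lesssim\delta$ for all $y\in\mathcal R_I$.

*Proof.* Let $\Phi(I)=\log_2\big(\operatorname{vol}(\mathcal R_I+\delta B)/\operatorname{vol}(\delta B)\big)$, so that $0\le\Phi\le d\log_2(2/\delta)$. Starting with $[n]$, process an interval $I$ as follows.

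Scan $I$ from the left, closing a nonempty *block* as soon as its $\Phi$-value is at least $\Phi(I)-1$. A remainder may be left over. The *pieces* are the last elements of the blocks, the blocks without their last elements, and the remainder. Empty sets are omitted.

If there are at least $2N^2$ blocks, choose the residue class of blocks modulo $N^2$ with the least total expected mass $m$. These blocks become separators and are not divided into pieces. The stretches between consecutive separators become groups. The stretch from the first separator through the last becomes a long node, and counts as one piece of $I$.

Now $I$ and each of these groups have at most $4N^2$ pieces. Join them by balanced binary trees of ordinary nodes. Last elements of blocks become points. The shortened blocks and the remainder have $\Phi<\Phi(I)-1$ and are processed recursively.

There are at most $Cd\log N$ rounds. Each adds at most $C\log N$ to the depth and at most $N^{-2}$ to the expected mass of the separators. This proves the depth bound and (a).

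For (b), note that symmetric convex bodies $K\subseteq K'$ with $\operatorname{vol}K'\le2\operatorname{vol}K$ satisfy $K'\subseteq2dK$. Indeed, let $h,h'$ be their half-widths in some direction, and let $s$ be the volume of the orthogonal central section of $K$. Then $\operatorname{vol}K\le2hs$ by Brunn's theorem, while $\operatorname{vol}K'\ge2h's/d$. So every block $I'$ of the processed interval $I$ satisfies
$$\mathcal R_I\subseteq2d(\mathcal R_{I'}+\delta B).\tag{5}$$

Let $e$ be a unit eigenvector, with eigenvalue $s$, of a John matrix of $\mathcal R_S$. Put $q=50d^3$ and suppose that $4d\delta\le s\le1/q$. In $q$ different blocks, (5) provides reachable vectors within $\delta$ of $se/(2d)$. Each has length at most $s$, so concatenating their coefficient sequences gives interval sums of length at most $2+qs\le3$. One third of their sum therefore lies in $\mathcal R_I$. Its component along $e$ is at least $qs/(12d)>2d(\sqrt d\,s+\delta)$, contradicting (5) for $I'=S$.

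So no eigenvalue lies in $[4d\delta,1/q]$. Let $V_S$ be spanned by the eigenvectors with eigenvalue above $1/q$. Then (5) gives (b). ∎

For an ordinary node $J$, let $\mathcal T(J)$ be the subtree rooted at $J$, with everything strictly below its long nodes deleted. It has fewer than $2^L$ nodes. Its leaves are points and long nodes.

### Approximate projections

For an ordinary or long node $I$, let
$$q_I(x)=|x|^2+\sigma^2\sum_{I'}|M_{I'}^{-1}x|^2 .$$
Here $I'$ runs over $I$ and its ancestors, $M_{I'}$ is a fixed John matrix of $\mathcal R_{I'}$, and the summand is $+\infty$ off the range of $M_{I'}$. Define $\Pi_I$ by $\langle y,\Pi_Iy\rangle=\sup_x\big(2\langle x,y\rangle-q_I(x)\big)$. For points and separators put $\Pi_I=0$.

Then $0\preceq\Pi_I\preceq1$, and $\Pi_I$ decreases down the tree. For ordinary and long nodes,
$$\Pi_I^{1/2}B\subseteq\sigma^{-1}\mathcal R_I,\qquad|(1-\Pi_I)y|\le\sigma\sqrt{dL}\quad(y\in\mathcal R_I).\tag{6}$$
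The first statement holds because $\Pi_I^{1/2}B=\{q_I\le1\}$. The second follows by taking $x=y$ in the supremum.

### The ends of groups

For a group $I$, followed by the separator $S$, put $P_I=P_S$ and $\Theta_I=\mathbb E_{\max I}\,\theta_I^+$. Let $M'_I$ be a John matrix of $(1-P_I)\mathcal R_I$, and put $X_I=M_I'\Theta_I$.

**Lemma 7.** Summing over all groups,
$$\sum_I\mathbb E|P_I\Theta_I|\lesssim N^{-2},\qquad\sum_I\mathbb E|X_I|\lesssim1,\qquad\sum_I\mathbb E\big(|X_I|-|\mathbb E_IX_I|\big)\lesssim N^{-4}.$$

*Proof.* The first bound follows from Lemma 6 and (2) applied to $S$. By (2) applied to $I$, we have $|\mathbb E_IX_I|\lesssim\mathbb E_Im(I)+\mathbb E_I|P_I\Theta_I|$. Thus $\sum_I\mathbb E|\mathbb E_IX_I|\lesssim1$.

Let $I_1<\dots<I_k$ be the groups at one depth of the tree. Then $k<n$. Choose $0<\delta'\lesssim\delta$ with $\|M_I'\|_{\rm op}\le\delta'$ for all groups. For a unit vector $e$, apply the induction hypothesis with parameter $N^{-4}$, vectors $M'_{I_j}e/\delta'$, filtration $\mathcal F_0,\mathcal F_{\max I_1},\dots,\mathcal F_{\max I_k}$, and tails $\theta_{I_j}^+$. The increments of these tails have total expected dual norm at most 1.

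Average the resulting inequality over $e$. Since $\mathcal F_{I_j}\supseteq\mathcal F_{\max I_{j-1}}$, Jensen's inequality gives
$$\sum_j\mathbb E\big(|X_{I_j}|-|\mathbb E_{I_j}X_{I_j}|\big)\le N^{-4}\sum_j\mathbb E|X_{I_j}|+d\,\delta'\,W(N^{-4}).$$
For large $C_0$ we have $W(N^{-4})\le RN^4$, so the last term is $\lesssim N^{-4}$. Summing over the depths gives the second bound, and then the third. ∎

## 5. The filter

This section is deterministic. Fix an ordinary node $J$ and a vector $w$ with
$$|w|\le2R^{10},\qquad\langle w,\Pi_Jw\rangle\le1 .$$
By (6), $|\langle w,v_t\rangle|\le2$ for $t\in J$. Call $I\in\mathcal T(J)$ *good* if $\langle w,\Pi_Iw\rangle\ge\frac14$. Ancestors of good nodes are good.

For a good ordinary node put $u_I=\Pi_Iw/\langle w,\Pi_Iw\rangle$. For a long node $I$ with first separator $S$, Lemma 6 and (6) give
$$\|\Pi_I^{1/2}(1-P_S)\|_{\rm op}\lesssim\delta/\sigma\le\sigma.\tag{7}$$
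If this long node is good, then $|P_Sw|\ge\frac13$, and we put $u_I=P_Sw/|P_Sw|^2$. In both cases $\langle w,u_I\rangle=1$ and $|u_I|\le3$.

The filter visits the nodes of $\mathcal T(J)$ in preorder, from left to right, and makes one *move* at each. An auxiliary vector $\nu$ is defined backwards in time. It is zero after the last move. Its values before and after the move at $I$ satisfy
$$\nu_{\rm before}=\begin{cases}(1-\sigma^2)\nu_{\rm after}+\sigma^2u_I&\text{if $I$ is good and ordinary},\\ u_I&\text{if $I$ is good and long},\\ \nu_{\rm after}&\text{otherwise.}\end{cases}$$
Thus $|\nu|\le3$. For a state $z\in\mathbb R^d$ put $\zeta=\langle w,z\rangle$, and define the *energy*
$$\mathcal E(z)=|z-\zeta\nu|^2+\zeta^2=\langle Dz,z\rangle,$$
where $D$ is symmetric. Explicitly,
$$Dz=z-\zeta\nu+\lambda w,\qquad\lambda=\zeta-\langle\nu,z-\zeta\nu\rangle.\tag{8}$$
Each of $|z|$, $|\zeta|$, $|\lambda|$ and $|\Pi_I^{1/2}Dz|$ is at most $C\sqrt{\mathcal E(z)}$. Also $\mathcal E(v_t)\le C$ and $\mathcal E(\Pi_I^{1/2}y)\le C|y|^2$.

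An *input* is a real vector $x$ indexed by the points of $\mathcal T(J)$. The state starts at 0. The moves are as follows, with $D$ computed from $\nu_{\rm before}$.

* **At a point $t$:** add $(x_t-cp_t)v_t$ to $z$, where $p_t=\langle Dz,v_t\rangle$.
* **At an ordinary node $I$:** subtract $\sigma^2\Pi_IDz$. Then, if $I$ is good, subtract $\sigma^2\zeta u_I$, using the updated $\zeta$.
* **At a long node with first separator $S$:** subtract the $D$-orthogonal projection of $z$ onto $V_S$.

All states are linear in $x$. For $t\in J$, let $z(t)$ be the state after all moves at nodes $I$ with $\min I\le t$.

### Energy and activity

At a point, the energy increases by
$$2p_t(x_t-cp_t)+(x_t-cp_t)^2\mathcal E(v_t)\le\frac2cx_t^2-\frac c2p_t^2 .$$

At an ordinary node, the first subtraction lowers the energy by at least $\sigma^2|\Pi_I^{1/2}Dz|^2$. The second subtraction, together with the change of $\nu$, preserves $z-\zeta\nu$ and multiplies $\zeta$ by $1-\sigma^2$. It lowers the energy by at least $\sigma^2\zeta^2$.

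At a long node, the energy falls by the energy of the subtracted vector. If the node is good, then $\langle Dz,u_I\rangle=\zeta$ and $u_I\in V_S$. So $\zeta=0$ after the move, and the change of $\nu$ has no effect on the energy.

Consequently, at all times,
$$\mathcal E(z)\le2|x|^2/c.\tag{9}$$

Define the *activity* of a node by
$$\operatorname{act}_I(x)=\frac3c\sum_{t\in I}x_t^2+(\text{energy on entering the subtree of }I)-(\text{energy on leaving it}).$$
This is a sum of nonnegative quadratic forms, one for each move in the subtree. A point contributes at least $x_t^2/c+cp_t^2/2$. We have $\operatorname{act}_J(x)\le3|x|^2/c$. Within the subtree of $I$, the energy varies by at most $3\operatorname{act}_I(x)$.

### Displacements

Let $y_I$ be the displacement made by the move at $I$, and let $\mathcal E$ be the energy just before it. By (6) and Lemma 6,
$$y_I\in C\sigma\sqrt{\mathcal E}\,\mathcal R_I\ \ (I\text{ ordinary}),\qquad y_I\in R^C\sqrt{\mathcal E}\,\mathcal R_S\ \ (I\text{ long, with first separator }S).\tag{10}$$
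If $|x|\le2$, then at every stage within the subtree of $I$,
$$\text{the total displacement since entering }I\text{ lies in }R^C\mathcal R_I.\tag{11}$$
Indeed, each move so far satisfies $y_{I'}\in R^C\mathcal R_{I'}$. Represent each by a coefficient sequence on its node $I'$, and add these sequences. Each index lies in at most $L$ nodes. Each partial sum differs from a difference of two states by parts of at most $L$ moves. So all coefficients and all interval sums are $\lesssim1$.

### Quiet nodes

Let $z_I$ be the state just before the move at $I$ if $I$ is ordinary, and just after it otherwise. In $Dz_I$, the matrix $D$ is the one used in that move.

**Lemma 8.** Let $|x|\le2$. Suppose $I$ is long, or $I$ is ordinary and $\operatorname{act}_I(x)\le\sigma^4$. Then:

(a) $|\Pi_I^{1/2}Dz_I|\lesssim\sigma$;

(b) $|\langle w,z_I\rangle|\lesssim\sigma$ if $I$ is good;

(c) $|z(t)-z_I|\lesssim\sigma^{1/4}$ for all $t\in I$.

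*Proof.* For a long node, $Dz_I\perp V_S$, so (7) gives (a). Parts (b) and (c) hold with zero error. For an ordinary node, (a) and (b) follow from the energy losses of its own move.

To prove (c) for an ordinary node, let $z_I+y$ be any state reached within its subtree. By (a), (6) and (11),
$$|\langle Dz_I,y\rangle|\le|\Pi_I^{1/2}Dz_I|\,|y|+|Dz_I|\,|(1-\Pi_I)y|\lesssim\sigma .$$
If $I$ is not good, then $\nu$ is constant in its subtree. Hence
$$\mathcal E(y)=\mathcal E(z_I+y)-\mathcal E(z_I)-2\langle Dz_I,y\rangle\lesssim\sigma,$$
and $|y|\lesssim\sigma^{1/2}$.

Suppose $I$ is good. After the move at any good ordinary node of its subtree, $|\zeta|\lesssim\sigma$. Before the next such move, or the end of the subtree, the filter traverses at most $L+1$ subtrees. Each of these is a leaf of $\mathcal T(J)$ or is rooted at an ordinary node that is not good. Within each, the state moves by $\lesssim\sigma^{1/2}$: for leaves by the activity bound, and otherwise by the case just proved.

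Thus $|\zeta|\lesssim\sigma^{1/2}$ throughout. Replacing the current $\nu$ by its value on entering $I$ therefore changes the energy by $\lesssim\sigma^{1/2}$. The displayed identity now gives $|y|^2\lesssim\sigma^{1/2}$. ∎

### Returning to zero

**Lemma 9.** Let $\Lambda$ be a set of points of $\mathcal T(J)$. There is a subset $\Lambda^*$ with $|\Lambda\setminus\Lambda^*|\lesssim1$, and there are inputs $x^i$ for $i\in\Lambda^*$, supported on $\{t\in\Lambda:t\ge i\}$ and with $x^i_i=1$, such that:

(a) $|\sum_if_ix^i|\le2|f|$ for every real vector $f$;

(b) $\sum_{i<t}(x_t^i)^2\le c$ for every $t\in\Lambda^*$;

(c) the final state for the input $x^i$ lies in $2\cdot4^{-L}\mathcal R_J$.

*Proof.* By (11), the final state for $x\in\mathbb R^\Lambda$ is $M_JAx$, where $A$ has rank at most $d$ and $\|A\|_{\rm op}\lesssim1$. Put $\Gamma=1+16^LA^TA$. For each $i\in\Lambda$, let $x^i$ minimize $\langle x,\Gamma x\rangle$ subject to the stated support and $x_i=1$. Call the minimum $\pi_i$, so that $\pi_i\ge1$.

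The $x^i$ are $\Gamma$-orthogonal and form a triangular basis with unit diagonal. Hence $\sum_i\log\pi_i=\log\det\Gamma\lesssim1$. Take $\Lambda^*=\{i:\pi_i\le1+c\}$. The cardinality bound, (a) and (c) follow.

For (b), use $\sum_{i\in\Lambda}(x^i_t)^2/\pi_i=(\Gamma^{-1})_{tt}\le1$. For $t\in\Lambda^*$, this bounds the sum in (b) by $(1+c)(1-1/\pi_t)\le c$. ∎

## 6. Random windows

Define a probability measure on $\Omega\times[n]$ by $\mathbb Q(\omega,t)=\mathbb P(\omega)m_t(\omega)$, and write $\tau$ for the second coordinate.

We recursively declare certain nodes to be *windows*. The root is a window. Every ordinary or long window is partitioned into further windows, its *successors*. **The event that $J$ is a window, and every choice made at $J$ in this construction, will be $\mathcal F_J$-measurable.** Each index lies in at most $L$ windows, so
$$\mathbb E\sum_{J\text{ window}}m(J)\le L.\tag{12}$$

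Work on an atom $F$ of $\mathcal F_J$ on which $J$ is an ordinary or long window. Let $\mathbb Q_J$ be $\mathbb Q$ conditioned on $F\times J$, and put
$$\beta_J=\mathbb E_{\mathbb Q_J}\frac{b_\tau}{m_\tau},\qquad\kappa_J=|\Pi_J^{1/2}\beta_J|,\qquad w_J=\begin{cases}\beta_J/\kappa_J&\text{if }\kappa_J\ge R^{-10},\\0&\text{otherwise.}\end{cases}$$

The successors of a long window are its children.

An ordinary window $J$ uses the filter of Section 5 with the vector $w$ **of its predecessor**. The root uses its own vector. The window also has a set of *live* points $i$, each with an input $x^i$. For the root and for groups, all points of $\mathcal T(J)$ are live, and the $x^i$ are the coordinate vectors. Other ordinary windows receive these data from their predecessor.

At an ordinary window $J$ we take three steps.

**Step 1: select the heavy points.** Put $q_t=\mathbb Q_J(\tau=t)$ and
$$\psi(j)=\frac1{\mathbb E_Jm(J)}\sum_{t\text{ live},\ q_t\ge\sigma^{5j}}\mathbb E_Ja_t\ \in[0,R^3].$$
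Some integer $0\le j\le8\ell$ satisfies $\psi(j+1)\le2\psi(j)+1/L$, since otherwise $\psi$ would exceed $R^3$. Fix such a $j$. A live point is

* *selected* if $q_t\ge\sigma^{5j}$;
* *discarded* if $\sigma^{5j+5}\le q_t<\sigma^{5j}$;
* *light* otherwise.

Let $H_J$ be the set of selected points. Then $|H_J|\le\sigma^{-5j}$.

**Step 2: choose the successors.** They are the maximal proper descendants $I$ of $J$ in $\mathcal T(J)$ that are leaves of $\mathcal T(J)$ or satisfy
$$\sum_{i\in H_J}\operatorname{act}_I(x^i)\le\sigma^4.\tag{13}$$
At each depth, at most $12|H_J|/(c\sigma^4)$ nodes violate (13). So there are $\lesssim\sigma^{-5j-4}$ successors. For large $C_2$, this number and $|H_J|$ are at most $N$. Every selected point $i$ is itself a successor, because $x_i^i=1$.

**Step 3: pass on the light points.** For each ordinary successor $I$, apply Lemma 9 to the filter on $I$ with vector $w_J$, taking for $\Lambda$ the light points in $I$. The points of $\Lambda^*$, with their inputs, are live in $I$. The points of $\Lambda\setminus\Lambda^*$ are *lost*. So are the light points that are themselves successors of $J$.

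The points lost at $J$ have total weight $\sum q_t\lesssim\sigma$. By (12),
$$\mathbb E\sum_{t\text{ lost}}m_t\lesssim\sigma.\tag{14}$$
Every index outside the separators is eventually selected, discarded or lost, exactly once. The choice of $j$, together with (12), (14) and Lemma 6(a), gives
$$\sum_t\mathbb Ea_t\le2\,\mathbb E\sum_{i\text{ selected}}a_i+2.\tag{15}$$

### Random inputs

For an ordinary window $J$, let $\mathbb P_J$ be the marginal of $\mathbb Q_J$ on $F$, with one exception. If $J$ is a group and $X_J$ does not vanish on $F$, let $\mathbb P_J$ be the mixture that gives weight $N^{-2}$ to this marginal and weight $1-N^{-2}$ to the probability on $F$ proportional to $|X_J|\,\mathbb P$.

For $i\in H_J$ put
$$\eta_i=\mathbf 1_{\xi_i>0}-\mathbb P_J(\xi_i>0\mid\mathcal F_{i-1}).$$
Then $\mathbb E_{i-1}\eta_i\xi_i$ is a convex combination of $\mathbb E_{i-1}\xi_i^+$ and $\mathbb E_{i-1}\xi_i^-$. Hence
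$$\mathbb E_{i-1}\eta_i\xi_i\ge a_i/2.\tag{16}$$
Under $\mathbb P_J$, the $\eta_i$ are martingale differences bounded by 1. For every fixed vector $f$, Azuma's inequality gives
$$\mathbb Q_J\big(|\langle f,\eta\rangle|>s|f|\big)\le2N^2e^{-s^2/2}.\tag{17}$$

Run the filter of $J$ on the input $\sum_{i\in H_J}\eta_ix^i$. On $F$, each state is a fixed linear function of $\eta$. Call the operator norm of such a function its *size*.

For a unit vector $f$, the input $\sum f_ix^i$ has length at most 2. By (13) and Cauchy–Schwarz, its activity in each ordinary successor is at most $\sigma^4$. So (9), (11) and Lemma 8 give bounds on sizes. From (17) we obtain two rules.

**(N1)** For at most $2^{L+2}$ linear functions with values in $\mathbb R^{d+1}$ and size at most $s$, the $\mathbb Q_J$-expectation of the largest length is $\lesssim s$.

**(N2)** For at most $3N$ scalar linear functions, outside an event of $\mathbb Q_J$-probability $N^{-2}$, each is bounded by $C\sqrt{\log N}$ times its size.

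We always have $|\eta|\le\sqrt N$. So the exceptional event in (N2) contributes negligibly to the expectation of any quantity of size $\lesssim1$.

### The basic identity

In the window $J$, the move at a point $t$ has displacement $(\eta_t\mathbf 1_{t\in H_J}+\phi_t)v_t$, where
$$\phi_t=\sum_{i\in H_J,\ i<t}\eta_ix_t^i-cp_t$$
is $\mathcal F_{t-1}$-measurable. At every other node $I$, the displacement $y_I$ is $\mathcal F_I$-measurable. Summation by parts gives
$$\sum_{I\in\mathcal T(J)}\langle y_I,\theta_I\rangle=\langle z(\max J),\theta_J^+\rangle+\sum_{t\in J}\langle z(t),b_t\rangle .$$
Sum over the ordinary windows and take expectations. This yields
$$\mathbb E\sum_{i\text{ selected}}\eta_i\xi_i=-\Sigma_1-\Sigma_2+\Sigma_3+\Sigma_4,\tag{18}$$
where
$$\Sigma_1=\mathbb E\sum_J\sum_{\text{points }t\in\mathcal T(J)}\phi_t\xi_t,\qquad \Sigma_2=\mathbb E\sum_J\sum_{\text{other }I\in\mathcal T(J)}\langle y_I,\mathbb E_I\theta_I\rangle,$$
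$$\Sigma_3=\mathbb E\sum_J\langle z(\max J),\theta_J^+\rangle,\qquad\Sigma_4=\mathbb E\sum_J\sum_{t\in J}\langle z(t),b_t\rangle .$$
In each summand, $\phi$, $y$ and $z$ refer to the filter of $J$.

## 7. The four estimates

### The term $\Sigma_1$

If the point $t$ lies inside an ordinary successor of $J$, then $\phi_t$ has size $\lesssim\sigma^2$ by (13). These terms are negligible by (N1), (12) and $|\xi_t|\le R^3m_t$.

Otherwise $t$ is itself a successor of $J$. For each $\omega$, this happens for exactly one $J$. By (9), $cp_t$ has size at most $C\sqrt c$. By Lemma 9, the other part of $\phi_t$ has size at most $\sqrt c$, unless $t$ is lost, in which case it has size at most 2. So (N2) and (14) give
$$|\Sigma_1|\le C\sqrt{c\log N}\sum_t\mathbb E|\xi_t|+\text{negligible}.\tag{19}$$

### The term $\Sigma_2$

By (2) and (10), an ordinary node $I$ contributes $\lesssim\sigma\,\mathbb E_J[\sqrt{\mathcal E}\,m(I)]$, conditionally on $\mathcal F_J$. Summing over $I\in\mathcal T(J)$ and using (N1) gives
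$$\lesssim\sigma\,\mathbb E_J\big[m(J)\max\sqrt{\mathcal E}\big]\lesssim\sigma\,\mathbb E_Jm(J).$$
A long node with first separator $S$ contributes $\lesssim\sqrt N\,\mathbb E_Jm(S)$, and it occurs for at most $L$ windows. By (12) and Lemma 6(a), $\Sigma_2$ is negligible.

### The term $\Sigma_3$

Let $I$ be the root or a group, and consider the ordinary windows $J\ne I$ in $\mathcal T(I)$. Together they select at most $2^L$ points. By Lemma 9(c), the final state of $J$ lies in $2|H_J|4^{-L}\mathcal R_I$. It is $\mathcal F_{\max I}$-measurable. These windows therefore contribute at most
$$2^{1-L}\,\mathbb E\big(2m(I)+|P_I\Theta_I|+\sqrt d\,|X_I|\big),$$
where the last two terms are absent for the root. By Lemma 7, the total is negligible. The root window itself contributes zero, since $\theta_{n+1}=0$.

It remains to treat a group $I$ itself. By (11), its final state is $\sum_{i\in H_I}\eta_i\rho_i$ with $\mathcal F_I$-measurable vectors $\rho_i\in R^C\mathcal R_I$. Splitting $\rho_i$ by the projection $P_I$ gives
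$$|\mathbb E_I\,\eta_i\langle\rho_i,\Theta_I\rangle|\lesssim\mathbb E_I|P_I\Theta_I|+|\mathbb E_I\,\eta_iX_I| .$$
Since $\eta_i$ has mean zero under the mixture $\mathbb P_I$, we have $\big|\mathbb E_I\,\eta_i|X_I|\big|\le2N^{-2}\,\mathbb E_I|X_I|$.

Let $e$ be a unit vector in the direction of $\mathbb E_IX_I$. The identity $\big|X-|X|e\big|^2=2|X|(|X|-\langle X,e\rangle)$ and Cauchy–Schwarz give
$$|\mathbb E_I\,\eta_iX_I|\le2N^{-2}\,\mathbb E_I|X_I|+\Big(2\,\mathbb E_I|X_I|\,\big(\mathbb E_I|X_I|-|\mathbb E_IX_I|\big)\Big)^{1/2}.$$
Each group selects at most $N$ points. By Lemma 7 and Cauchy–Schwarz, all groups together contribute $\lesssim N\cdot N^{-2}$. So $\Sigma_3$ is negligible.

### The term $\Sigma_4$

We now work under $\mathbb Q$. Let $J_0,J_1,\dots$ be the chain of windows containing $\tau$, held constant once it reaches a point or a separator. This happens in fewer than $L$ steps.

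Define a filtration $(\mathcal G_k)$ as follows. Where $J_k=J$ is ordinary or long, the atoms of $\mathcal G_k$ are the sets $F\times J$ of Section 6. Elsewhere they are singletons. Put
$$\beta_k=\mathbb E_{\mathbb Q}[b_\tau/m_\tau\mid\mathcal G_k],\qquad\Pi_k=\Pi_{J_k},$$
and let the index $-1$ mean the same as $0$. Then $(\beta_k)$ is a martingale in the dual unit ball, and $(\Pi_k)$ is adapted and decreasing.

If $J_k$ is ordinary, let $Z_k$ be the state $z_{J_{k+1}}$ of the filter of $J_k$. Otherwise let $Z_k=0$. Then $Z_k$ is $\mathcal G_{k+1}$-measurable. By Lemma 8(c) and (N1),
$$\Sigma_4=\sum_k\mathbb E_{\mathbb Q}\langle Z_k,\beta_{k+1}\rangle+\text{negligible}.$$

Fix $k$ and work where $J_k$ is ordinary. Abbreviate
$$Z=Z_k,\quad\beta=\beta_{k-1},\quad\beta'=\beta_{k+1},\quad\Pi=\Pi_{k-1},\quad\Pi'=\Pi_{k+1},\quad G=\Pi-\Pi'.$$
Let $\kappa,\alpha,\Delta$ be the quantities of Lemma 5 for the step from $(\beta,\Pi)$ to $(\beta',\Pi')$. We will apply Lemmas 4 and 5 to even and odd $k$ separately. The filter of $J_k$ uses $w=\beta/\kappa$, unless $\kappa<R^{-10}$.

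Put $T=C\sqrt{(\log N)/c}$ with a sufficiently large $C$, and decompose
$$\langle Z,\beta'\rangle=\langle(1-\Pi)Z,\beta'\rangle+\langle GZ,\beta'-\beta\rangle+\underbrace{\langle GZ,\beta\rangle+\langle\Pi'Z,\beta'\rangle}_{\Xi}.$$

**First term.** By (6) and (11), $(1-\Pi)Z$ has size $\lesssim\sigma$ for each possible successor. This term is negligible by (N1).

**Second term.** Let $\mathcal H$ be generated by $\mathcal G_k$ and $J_{k+1}$. The matrix $G$ is $\mathcal H$-measurable. Successors of $\mathbb Q_{J_k}$-probability less than $N^{-3}$ have total probability at most $N^{-2}$. We may replace $GZ$ by zero on them, with negligible error.

On each other successor, $\langle x,GZ\rangle$ is a linear function of $\eta$ of size at most
$$Cc^{-1/2}|Gx|\le Cc^{-1/2}\langle x,Gx\rangle^{1/2}.$$
Conditionally on $\mathcal H$, (17) holds there with $N^5$ in place of $N^2$. So the vectors $GZ/T$ satisfy the hypothesis of Lemma 4. The second terms contribute at most $CT\sqrt\ell$ in total.

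**The term $\Xi$.** By (N2) and (9), we may assume that
$$|\zeta|\le T,\qquad|\lambda|\le T,\qquad|\langle GZ,\beta\rangle|\le T\alpha\kappa,$$
where $\zeta$ and $\lambda$ are those of $Z$ in (8). Write $\approx$ for equality up to errors controlled by linear functions of size $\lesssim\sigma$. Such errors are negligible by (N1). Lemma 8(a) and (8) give
$$\Pi'^{1/2}Z\approx\Pi'^{1/2}(\zeta\nu-\lambda w).\tag{20}$$
This also holds when $J_{k+1}$ is a point, since then $\Pi'=0$. There are three cases.

1. *$\kappa<R^{-10}$.* Then $w=0$ and $\zeta=0$, so $\Xi\approx\langle GZ,\beta\rangle\le TR^{-10}$.

2. *$\kappa\ge R^{-10}$ and $J_{k+1}$ is not good.* Then $\alpha^2=1-\langle w,\Pi'w\rangle>\frac34$. By (20), up to negligible errors,
$$\Xi\le T\kappa+4T(\kappa+\Delta)\le CT(\alpha^2\kappa+\alpha\Delta).$$

3. *$\kappa\ge R^{-10}$ and $J_{k+1}$ is good.* Lemma 8(b) gives $\langle\Pi Z,w\rangle\approx\zeta\approx0$. With (20), this yields $\lambda\langle w,\Pi'w\rangle\approx\langle GZ,w\rangle$. So $|\lambda|\le4T\alpha$ up to a negligible error. Moreover,
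$$\Xi=\langle\Pi Z,\beta\rangle+\langle\Pi'Z,\beta'-\beta\rangle\approx-\lambda\langle\Pi'w,\beta'-\beta\rangle .$$
Hence $\Xi\le4T\alpha\Delta$ up to a negligible error.

By Lemma 5, the terms $\Xi$ contribute at most $CT\ell^3$ in total. Therefore
$$\Sigma_4\le CT\ell^3.\tag{21}$$

### Conclusion

Combining (15), (16), (18), (19) and (21),
$$\sum_t\mathbb Ea_t\le\frac{C\gamma}{\sqrt{C_3}}\sum_t\mathbb E|\xi_t|+\frac{C\,C_2\sqrt{C_3}}{\gamma}\,\ell^5 .$$
For large $C_3$, and then large $C_4$, this is (1). Neither choice depends on $C_0$ or on $n$. This proves Theorem 3, and with it Theorem 1. ∎

## 8. Proof of Corollary 2

**(a)** Use $\mathbb E\|g\|_\infty\le C\sqrt{\log2d}$.

**(b)** The unit ball of $\ell_p^d$ lies in $d^{1/2-1/p}B$, and $\mathbb E\|g\|_p\le d^{1/p}\,\mathbb E\|g\|_\infty$. Apply Theorem 1 and Chobanyan's inequality.

**(c)** Dadush, Nikolov, Talwar and Tomczak-Jaegermann [DNTT] proved that there is an invertible linear map $A$ with $AK\subseteq B$ and
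$$\mathbb E\|A^{-1}g\|\le C\log^{5/2}(2d)\operatorname{vb}(K,X).$$
Apply Theorem 1 to the vectors $Av_t$ and the norm $\|A^{-1}\cdot\|$.

**(d)** Let $W=\operatorname{pre}(K,X)$. Consider finite families $V_1,\dots,V_n$ of vectors in $K$, with weights in $[0,1]$ whose sum over each family is an integer. We claim that the weights can be rounded to $0$ or $1$, preserving these sums, so that each prefix of families has error at most $2W$.

We use binary rounding as in [LSV]. By approximation, assume the weights are multiples of $2^{-j}$. In each family, an even number of them are odd multiples. Pair these, and sign the half-differences $(v-v')/2\in K$ in the order of the families. Moving the weights of each pair by $\pm2^{-j}$ accordingly removes the last binary digit, with error at most $2^{1-j}W$. Summing over the digits proves the claim. A single vector $v$ with an arbitrary weight is covered by the family $(v,0)$.

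Now split recursively, as in [BD]. A part destined for $s$ classes is divided in the proportion $\lfloor s/2\rfloor:\lceil s/2\rceil$. The error of a part destined for $s'$ classes enters each of those classes with the factor $1/s'$. Along a branch, these factors have bounded sum. So each class has error at most $CW$.

For $r$-selections, first reduce each $V_i$ to $r$ elements using the weights $r/|V_i|$, and then split in the same way. Part (c) completes the proof. ∎
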